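# Efficient Euclidean List Decoding Within Half a Bit of Capacity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study polynomial-time list decoding over the real channel on which a transmitter of power $P$ faces an omniscient jammer of power $N$. The list-decoding capacity $\frac12\log\frac PN$ is attained by random codes, for which no efficient decoder is known. For every $P>N$, we construct explicit codes of positive rate, with deterministic polynomial-time encoding and list decoding, whose gap to capacity is at most $\frac12+\varepsilon$ bit. Their rate therefore reaches the Rankin bound $\frac12\log\frac P{2N}$, which no uniquely decodable code can exceed. We also construct explicit lattices that are list decodable in polynomial time up to $1/\sqrt2-\varepsilon$ times the effective radius. This is larger than the packing radius of every lattice with the same determinant, whereas earlier efficient decoders miss the effective radius by a factor that grows with the dimension. The proofs rest on a soft-decision decoder for explicit subcodes of algebraic geometry codes over a fixed field. It combines hidden-derivative interpolation with a root-finding procedure for differential equations in constant characteristic.

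## I. Introduction and prior work

Alice encodes a message as a vector $\mathbf x\in\mathbb R^n$ with $\|\mathbf x\|^2\le nP$ and sends it to Bob. A jammer, James, knows the code and sees $\mathbf x$. He adds any vector $\mathbf s$ with $\|\mathbf s\|^2\le nN$, so that Bob observes $\mathbf y=\mathbf x+\mathbf s$.

If Bob must name the message, this is a sphere-packing problem whose optimal rate is unknown. Blachman [1], using a theorem of Rankin [2], showed that the rate is zero when $P\le 2N$ and is otherwise at most
$$R_{\rm Rankin}:=\tfrac12\log\tfrac P{2N}.$$
Kabatiansky and Levenshtein [3] later sharpened this bound.

If Bob may output a list of polynomial size, then the optimal rate is known to be
$$C_{\rm LD}:=\tfrac12\log\tfrac PN.$$
A proof of this folklore result is given by Zhang, Vatedka, Jaggi and Sarwate [4, App. D]. Zhang and Vatedka [5] studied the list sizes of random spherical codes, lattice codes and infinite constellations. These results show that the list is short, but they do not provide an efficient way of finding it.

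The algorithmic question has mostly been studied for lattices. The *effective radius* $r_{\rm eff}(\Lambda)$ of a lattice $\Lambda\subset\mathbb R^n$ is the radius of a ball of volume $\det\Lambda$. It plays the role of capacity, since a ball of radius $(1+\varepsilon)r_{\rm eff}$ contains $(1+\varepsilon)^n$ lattice points on average. Minkowski's bound says that the minimum distance is at most $2r_{\rm eff}$, so the task of approaching $r_{\rm eff}$ is often called decoding near Minkowski's bound.

Micciancio and Nicolosi [6], and Grigorescu and Peikert [7], gave decoders for Barnes–Wall lattices whose radius is smaller than $r_{\rm eff}$ by a factor of order $n^{1/4}$. Ducas and Pierrot [8] reduced the factor to $O(\log n)$ with discrete-logarithm lattices. Mook and Peikert [9] obtained $O(\sqrt{\log n})$ from BCH codes, and Bennett and Peikert [10] obtained the same order from Reed–Solomon codes. Kirshanova and Malygina [11] reached $(\log n)^{\varepsilon+o(1)}$ with algebraic geometry (AG) codes.

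For the Hamming metric, Brakensiek, Chen, Putterman, Zhang and Zheng [12] recently showed that Reed–Solomon codes over prime fields are efficiently list decodable up to capacity; see also [13], [14]. Their interpolation step uses derivatives of the message as additional variables, although the decoder never observes them. We adapt this method of *hidden derivatives* to Euclidean noise.

We address two questions. How close to capacity can a polynomial-time decoder operate? In particular, can it reach parameters at which unique decoding is impossible even with unlimited computation? We come within half a bit of capacity and answer the second question affirmatively. We do not close the remaining half bit.

### A. Organization of the paper

Sec. II describes the results and the ideas behind them, and Sec. III relates them to earlier work. Secs. IV and V fix notation and collect the facts that we use. The theorems are stated in Sec. VI. The soft-decision decoder is developed in Secs. VII and VIII. It is applied to power-constrained codes in Sec. IX and to lattices in Sec. X. Sec. XI lists open questions, and the appendices prove three auxiliary lemmas.

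## II. Overview of results and proof techniques

### A. Overview of results

- **Power-constrained codes.** For all $P>N$, there are explicit, efficiently list-decodable codes of any rate below a quantity $R_{\rm eff}$. This quantity is positive and is at least $C_{\rm LD}-\frac12$.
- **Lattices.** There are explicit lattices that are efficiently list decodable to radius $(1/\sqrt2-\varepsilon)r_{\rm eff}$. In high dimensions, no lattice is uniquely decodable beyond $0.661\,r_{\rm eff}$ [3].
- **Soft-decision decoding.** Over $\mathbb F_q$ with $q=p^2$, explicit linear codes of rate $1-\theta-\varepsilon$ can be decoded from input lists whose sizes have geometric mean at most $p^\theta$. The sizes may vary arbitrarily between coordinates, and weights are allowed.

### B. Proof techniques

*1) Costs that add up.* We use concatenation [15], with inner blocks of constant dimension. The usual difficulty is that James can distribute his energy unevenly among the blocks. We assign to each inner codeword a cost that is bounded by an affine function of its squared distance from the received block. The total cost of the transmitted word is then bounded regardless of how James divides his energy. A good inner code makes these costs satisfy a Kraft inequality.

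*2) Interpolation.* We find a differential equation satisfied by every message function of small total cost. The monomials in the derivatives are indexed by integer partitions. The bound on the number of conditions needed for a zero of order $\mu$ then grows exponentially in $\mu$. We let $\mu$ decrease linearly with the cost, so that the Kraft inequality controls the total number of conditions.

*3) Root finding.* In constant characteristic, a differential equation can have exponentially many solutions. We expand a solution in blocks of $O(\log n)$ coefficients. All but a constant number of blocks obey a linear equation that can be computed from the preceding blocks, and only a constant number of different linear operators occur. An explicit subcode meets the kernels of these operators so rarely that a tree search finishes in polynomial time.

## III. Comparison with other works

The backward Taylor substitution in Sec. VII, and the idea of restricting a weighted degree in the derivatives, are due to [12]. Choosing multiplicities according to reliabilities is due to Koetter and Vardy [16]. The running times in [12], [13] are exponential in the derivative order, and their fields grow with the length. We need a derivative order that is a fixed power of the field size, so we work with AG codes over a constant field.

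The root finder of Kopparty [17], as used in [12], requires a characteristic larger than the message degree and does not apply here. Ours borrows the rescaling step of Roth and Ruckenstein [18]. It also borrows the blockwise subspace restrictions that Guruswami and Xing [19] introduced for linear equations. Xing, Yuan and Zhu [20] recently achieved Hamming list-decoding capacity with AG codes by a different method. Their main theorem concerns hard decisions.

A bounded gap to capacity, with a worse constant, can already be obtained by classical multilevel methods; Lemma 10 is an example. For orientation, the Blokh–Zyablov expression, which Guruswami and Rudra [21] attain for binary list decoding, has the Euclidean analogue $C_{\rm LD}-\frac12(1-N/P)\log e$. Its high-SNR gap of $0.72$ bit corresponds to the radius $0.607\,r_{\rm eff}$, which is below the bound of [3]. We do not use this comparison in any proof.

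| Reference | Radius divided by $r_{\rm eff}$ | Type of result |
|---|---|---|
| [6], [7] | $\Theta(n^{-1/4})$ | Polynomial-time decoder |
| [8] | $\Omega(1/\log n)$ | Polynomial-time decoder |
| [9], [10] | $\Omega(1/\sqrt{\log n})$ | Polynomial-time decoder |
| [11] | $(\log n)^{-\varepsilon-o(1)}$ | Polynomial-time decoder |
| [3] | $\le0.661$ | Limit for unique decoding |
| **This work** | $1/\sqrt2-\varepsilon\approx0.707$ | Polynomial-time list decoder |
| Volume argument | $\le1+o(1)$ | Limit for list decoding |

*Table I. Decoding of lattices from worst-case Euclidean noise.*

## IV. Notation

Vectors are in boldface, $\|\cdot\|$ is the Euclidean norm, and $\mathcal B^n(\mathbf y,r)$ is the closed ball of radius $r$ about $\mathbf y$. We write $\log$ for the binary logarithm and $\ln$ for the natural one. Throughout, $p$ is an odd prime and $q=p^2$. The outer code has length $M$, the inner blocks have dimension $b$, and $n=bM$. The $i$th block of $\mathbf y$ is $\mathbf y_i$.

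For a divisor $A$, $L(A)$ is its Riemann–Roch space. For a power series in $t$, $v(\cdot)$ is its order of vanishing. For a polynomial whose coefficients are power series, $v(\cdot)$ is the least order of a coefficient.

## V. Preliminaries

**Efficiency.** The parameters $P,N,\varepsilon,p,\theta$ are constants, and the exponents of our polynomial bounds may depend on them. All algorithms are deterministic and may contain tables of constant size. Received vectors have rational coordinates, and their bit length counts as part of the input. A lattice or linear code is *explicit* if a basis can be computed in polynomial time.

**Costs.** A function $c:\mathbb F_q\to[0,1]$ is *admissible* if
$$\sum_{a:\,c(a)<1}p^{-c(a)}\le1.\tag{1}$$
Increasing costs preserves admissibility. The real constants in the costs of Secs. IX and X can therefore be rounded up to rationals, with an arbitrarily small loss in rate. We suppress this rounding.

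**Function fields.** We use the Garcia–Stichtenoth tower [22], [23, Sec. 7.4].

**Fact 1.** *For every $\ell\ge1$ there is a function field $F$ with constant field $\mathbb F_q$ and genus $g\le p^\ell$, and a separating element $\xi\in F$, with the following properties.*

1. *The only pole of $\xi$ is a rational place $\mathfrak P_\infty$, and its order is $p^{\ell-1}$.*
2. *There are $M=(p-1)p^\ell$ other rational places $\mathfrak P_1,\dots,\mathfrak P_M$ such that $t_i:=\xi-\xi(\mathfrak P_i)$ is a uniformizer at $\mathfrak P_i$.*
3. *For fixed $p$, the expansions modulo $t_i^h$ of a basis of $L(a\mathfrak P_\infty)$, for all $i$, can be computed in time $\mathrm{poly}(M,a,h)$.*

For the last item, a basis is computed by the algorithm of Shum et al. [24], and the expansions follow by Hensel lifting in the tower. We also use Riemann's inequality $\dim L(a\mathfrak P_\infty)\ge a+1-g$.

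Let $D=d/d\xi$. It acts on expansions at $\mathfrak P_i$ as $d/dt_i$.

**Fact 2.** *There is an effective divisor $B$ of degree at most $6M/(p-1)$, supported away from $\mathfrak P_1,\dots,\mathfrak P_M$, such that $D^jf\in L(k\mathfrak P_\infty+jB)$ whenever $f\in L(k\mathfrak P_\infty)$ and $j,k\ge0$.*

*Proof.* Take $B=2(d\xi)_0+\mathfrak P_\infty$, where $(d\xi)_0$ is the zero divisor of $d\xi$. This differential has degree $2g-2$, and its pole divisor has degree at most $p^{\ell-1}+1$. Hence $\deg B\le6p^\ell$. Also, $d\xi=dt_i$ does not vanish at $\mathfrak P_i$.

At a place $\mathfrak P$ with uniformizer $\tau$, we have $Df=(df/d\tau)/(d\xi/d\tau)$. Thus $D$ preserves regularity outside the support of $B$. On the support, it lowers the valuation by at most $1+v_{\mathfrak P}(d\xi)$, which is at most the coefficient of $\mathfrak P$ in $B$. ∎

**Fact 3** (Backward Taylor formula). *For $m<p$ and $f\in\mathbb F_q[[t]]$, with $D=d/dt$,*
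$$f\equiv f(0)-\sum_{j=1}^m\frac{(-t)^j}{j!}D^jf\pmod{t^{m+1}}.$$

To see this, take $f=t^h$. The cases $h=0$ and $h>m$ are immediate. For $1\le h\le m$, the claim is the identity $\sum_j(-1)^j\binom hj=0$.

**Partitions.** Let $\Pi(W)$ be the number of integer partitions of size at most $W$. Summing the Hardy–Ramanujan formula [25] shows that $\Pi(W)$ is asymptotic to a constant times $W^{-1/2}\exp(\pi\sqrt{2W/3})$. Since $\sqrt{W+h}-\sqrt W\le h/(2\sqrt W)$, we obtain the following.

**Fact 4.** *For all large $W$ and all integers $h\ge0$, we have $\Pi(W+h)\le2e^{\beta h}\Pi(W)$, where $\beta=\pi/\sqrt{6W}$.*

**Fact 5** (Erdős–Lehner [26]). *As $w\to\infty$, all but a vanishing fraction of the partitions of $w$ have $(1+o(1))\frac{\sqrt{6w}}{2\pi}\ln w$ parts. By conjugation, the same estimate holds for the largest part.*

## VI. Formal statements of main results

For $P>N>0$, define
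$$R_{\rm eff}:=\begin{cases}\dfrac12\log\dfrac P{2N},&P/N\ge2e,\\[2mm](\log e)\displaystyle\max_{0<\rho\le1}\rho\Big(1-\frac NPe^{\rho}\Big),&1<P/N<2e.\end{cases}$$

**Theorem 1.** *Fix $P>N>0$ and $\varepsilon>0$. For infinitely many $n$, there is a code $\mathcal C\subset\mathcal B^n(\mathbf 0,\sqrt{nP})$ with $\frac1n\log|\mathcal C|\ge R_{\rm eff}-\varepsilon$ that can be constructed and encoded in polynomial time. Given any $\mathbf y$, the set $\mathcal C\cap\mathcal B^n(\mathbf y,\sqrt{nN})$ can be listed in polynomial time.*

*Proof.* See Sec. IX. ∎

**Remark 1.** We always have $R_{\rm eff}>0$ and $R_{\rm eff}\ge C_{\rm LD}-\frac12$. Positivity follows by taking $\rho$ small. The second inequality needs checking only for $2<P/N<2e$. There we take $\rho=\frac12+\frac12\ln\frac P{2N}$ and use $\rho e^\rho\le e^{2\rho-1}$.

**Theorem 2.** *Fix $\varepsilon>0$. For infinitely many $n$, there are an explicit full-rank lattice $\Lambda\subset\mathbb Q^n$ and a radius*
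$$r\ge\big(1/\sqrt2-\varepsilon\big)\,r_{\rm eff}(\Lambda)$$
*such that, given any $\mathbf y$, the set $\Lambda\cap\mathcal B^n(\mathbf y,r)$ can be listed in polynomial time.*

*Proof.* See Sec. X. ∎

**Remark 2.** Sphere packings have density at most $2^{-(0.599+o(1))n}$ [3]. The packing radius of any lattice is therefore less than $0.661\,r_{\rm eff}$ for large $n$. Theorem 2 exceeds this once $\varepsilon<0.04$.

In both theorems, the dimensions form a geometric progression. Both are derived from the following result.

**Theorem 3.** *For every $\varepsilon\in(0,1)$ there is a $p_0$ such that the following holds for each prime $p\ge p_0$, each rational $\theta\in(0,1)$, and all large $M=(p-1)p^\ell$. There is an explicit linear code $\mathcal A\subseteq\mathbb F_q^M$ of dimension at least $(1-\theta-\varepsilon)M$. Given rational admissible costs $c_1,\dots,c_M$, one can list in polynomial time all $\mathbf a\in\mathcal A$ with*
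$$\sum_{i=1}^Mc_i(a_i)\le\theta M.\tag{2}$$

*Proof.* See Secs. VII and VIII. ∎

## VII. Theorem 3: Interpolation from costs

### A. Parameters

We may assume that $\theta<1-\varepsilon$. Fix a rational $\gamma\in(0,\varepsilon/12]$ and set
$$k=\lfloor(1-\theta-7\gamma)M\rfloor,\qquad m=\lfloor\gamma p\rfloor,\qquad W=\left\lfloor\frac{\pi^2m^2}{6(1+\gamma)^2\ln^2m}\right\rfloor.$$
In this section, "large $p$" means large in terms of $\gamma$ alone. Codewords will be the vectors $(f(\mathfrak P_1),\dots,f(\mathfrak P_M))$, with $f$ in a subspace of $L(k\mathfrak P_\infty)$. This evaluation map is injective because $k<M$. Write
$$Jf:=(f,Df,\dots,D^mf).$$

Let $\mathcal P$ be the set of partitions of size at most $W$ that have at most $m$ parts, each at most $m$. All but a vanishing fraction of the partitions counted by $\Pi(W)$ have size at least $W/2$. Moreover, $\frac{\sqrt{6W}}{2\pi}\ln W\le m/(1+\gamma)$. Fact 5 and the definition of $W$ therefore give, for large $p$,
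$$|\mathcal P|\ge\tfrac12\Pi(W),\qquad\beta=\frac{\pi}{\sqrt{6W}}\le(1+2\gamma)\frac{\ln p}m.\tag{3}$$

To a partition $\lambda=(\lambda_1,\lambda_2,\dots)$ we attach the monomial $Y_\lambda=Y_{\lambda_1}Y_{\lambda_2}\cdots$. Its *weight* is the size of $\lambda$. We look for a polynomial
$$Q(Y_0,\dots,Y_m)=\sum_{u=0}^{\lfloor\gamma m\rfloor}\sum_{\lambda\in\mathcal P}A_{u,\lambda}\,Y_0^uY_\lambda,\qquad A_{u,\lambda}\in L(\lfloor\gamma mM\rfloor\mathfrak P_\infty).\tag{4}$$
Its total degree is at most $d_0:=2m<p$.

**Lemma 4.** *For large $p$ and any rational admissible costs, one can find in polynomial time a nonzero $Q$ of the form (4) with the following property. We have $Q(Jf)=0$ for every $f\in L(k\mathfrak P_\infty)$ whose evaluation vector satisfies (2).*

### B. Proof of Lemma 4

*1) The conditions.* For each $i$ and each $a\in\mathbb F_q$, put
$$\mu_i(a)=\max\{0,\lfloor m(1-3\gamma-c_i(a))\rfloor\}.$$
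Expand the coefficients of $Q$ at $\mathfrak P_i$, and require that
$$Q\Big(a-\sum_{j=1}^m\frac{(-t_i)^j}{j!}Y_j,\;Y_1,\dots,Y_m\Big)\equiv0\pmod{t_i^{\mu_i(a)}}\tag{5}$$
as a polynomial in $Y_1,\dots,Y_m$. These are homogeneous $\mathbb F_q$-linear conditions on the $A_{u,\lambda}$.

*2) Existence of a solution.* Each $Y_j$ introduced by the substitution comes with a factor $t_i^j$. The coefficient of $t_i^h$ in (5) thus involves only monomials of weight at most $W+h$. By Fact 4, (5) consists of at most
$$\mu_i(a)\,\Pi(W+\mu_i(a))\le2m\,\Pi(W)\,e^{\beta\mu_i(a)}$$
conditions, and it is empty when $\mu_i(a)=0$.

If $\mu_i(a)\ge1$, then $c_i(a)<1$, and (3) gives
$$e^{\beta\mu_i(a)}\le p^{(1+2\gamma)(1-3\gamma-c_i(a))}\le p^{1-\gamma}\,p^{-c_i(a)}.$$
Summing over $i$ and $a$ and using (1), there are at most $2mM\,\Pi(W)\,p^{1-\gamma}$ conditions in all.

Since $g\le M/(p-1)$, the number of unknowns is at least
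$$\gamma m\cdot\tfrac12\Pi(W)\cdot(\gamma mM-g)\ge\tfrac14\gamma^2m^2M\,\Pi(W).$$
This is the larger of the two numbers once $\gamma^2m>8p^{1-\gamma}$, which holds for large $p$. For fixed $p$, the system has $O(M)$ equations and unknowns, so Gaussian elimination finds a nonzero $Q$.

*3) Vanishing.* Suppose that the evaluation vector of $f$ satisfies (2). By Fact 3 and (5), $Q(Jf)$ vanishes at $\mathfrak P_i$ to order at least $\mu_i(f(\mathfrak P_i))$. These orders satisfy
$$\sum_i\mu_i(f(\mathfrak P_i))>m(1-3\gamma-\theta)M-M\ge m(1-\theta-4\gamma)M.$$
By Fact 2, the pole divisor of $Q(Jf)$ has degree at most
$$\gamma mM+(1+\gamma)mk+W\deg B.$$
Since $W=o(m^2)$ and $m<p$, the last term is at most $\gamma mM$ for large $p$. The pole degree is then at most $m(k+3\gamma M)\le m(1-\theta-4\gamma)M$. A nonzero function cannot have more zeros than poles, so $Q(Jf)=0$. ∎

## VIII. Theorem 3: Root finding in constant characteristic

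We now identify each function with its expansion in $t=t_1$. Let $\Delta$ be the least multiple of $p$ with $q^{\gamma\Delta}\ge M$, and set
$$\mathcal R=\mathbb F_q[t]/(t^\Delta),\qquad K=\lceil(k+1)/\Delta\rceil\le M.$$
Note that $|\mathcal R|=q^\Delta=M^{O(1)}$. Write $f=\sum_{j\ge0}t^{j\Delta}f_j$, where each *block* $f_j$ is a polynomial of degree less than $\Delta$. We also view blocks as elements of $\mathcal R$. The first $K$ blocks determine $f\in L(k\mathfrak P_\infty)$, because $K\Delta>k$.

Since $p$ divides $\Delta$, every series $z$ satisfies
$$J(t^\Delta z)=t^\Delta Jz.\tag{6}$$
In particular, $D$ and $J$ are well defined on $\mathcal R$.

### A. The subcode

Let $\mathcal T$ be the family of operators $T=\sum_{l=0}^m\sigma_lD^l$ on $\mathcal R$, where all $\sigma_l$ lie in $\mathcal R$ and at least one is a unit. Then $|\mathcal T|\le q^{(m+1)\Delta}=M^{O(1)}$.

**Lemma 5.** *Every $T\in\mathcal T$ satisfies $\dim_{\mathbb F_q}\ker T\le\gamma\Delta$.*

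*Proof.* Regard the $\sigma_l$ as polynomials of degree less than $\Delta$, and let $\omega=\min_l(v(\sigma_l)-l)$. Since some $\sigma_l$ is a unit, $\omega\le0$. Let $\sigma_l^*$ be the lowest nonzero coefficient of $\sigma_l$. For $w\ge0$,
$$Tt^w=\chi(w)t^{w+\omega}+\text{higher terms},\qquad\chi(X)=\sum_{l:\,v(\sigma_l)-l=\omega}\sigma_l^*\,X(X-1)\cdots(X-l+1).$$
The summands of $\chi$ have distinct degrees. So $\chi$ is nonzero and has at most $m$ roots in $\mathbb F_p$.

If $v(z)=w<\Delta$ and $\chi(w)\ne0$, then $v(Tz)=w+\omega<\Delta$, so $z\notin\ker T$. The valuations of nonzero kernel elements therefore take at most $m\Delta/p\le\gamma\Delta$ values. By row reduction, the number of these values equals the dimension of the kernel. ∎

**Lemma 6.** *One can construct in polynomial time subspaces $H_0,\dots,H_{K-1}\subseteq\mathcal R$, each of codimension at most $\lceil2\gamma\Delta\rceil$, such that*
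$$\prod_{j=0}^{K-1}|H_j\cap\ker T|\le3|\mathcal T|\qquad\text{for all }T\in\mathcal T.$$

*Proof.* Identify $\mathcal R$ with $\mathbb F_{q^\Delta}$ as an $\mathbb F_q$-vector space. For $\alpha\in\mathbb F_{q^\Delta}$, let $H(\alpha)$ consist of those $z$ for which the first $\lceil2\gamma\Delta\rceil$ coordinates of $\alpha z$ vanish. If $\alpha$ is uniform and $z\neq0$, then $\alpha z$ is uniform. Lemma 5 gives
$$\mathbb E\,|H(\alpha)\cap\ker T|\le1+q^{\gamma\Delta}q^{-2\gamma\Delta}\le1+1/M.$$
Let $\Phi_j=\sum_{T\in\mathcal T}\prod_{i<j}|H_i\cap\ker T|$. At step $j$, try every $\alpha$ and take $H_j=H(\alpha)$ minimizing $\Phi_{j+1}$. Then $\Phi_{j+1}\le(1+1/M)\Phi_j$, and so $\Phi_K\le e|\mathcal T|$. All sets enumerated here have polynomial size. ∎

Define $\mathcal A$ to be the evaluation code of
$$\mathcal F=\{f\in L(k\mathfrak P_\infty):f_j\in H_j\text{ for }0\le j<K\}.$$
We have $g\le\gamma M$ for large $p$, and $K\lceil2\gamma\Delta\rceil\le3\gamma M$ for large $M$. Hence
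$$\dim\mathcal A\ge k+1-g-K\lceil2\gamma\Delta\rceil\ge(1-\theta-11\gamma)M\ge(1-\theta-\varepsilon)M.$$

### B. Candidates for the next block

Fix the polynomial $Q$ of Lemma 4. A *prefix of level $j$* is a polynomial $u$ of degree less than $j\Delta$; the only prefix of level $0$ is zero. With $Z=(Z_0,\dots,Z_m)$, define
$$Q_u(Z)=t^{-\nu}Q(Ju+t^{j\Delta}Z)\bmod t^\Delta\ \in\mathcal R[Z],\qquad\nu=v\big(Q(Ju+t^{j\Delta}Z)\big).$$
A nonzero coefficient of $Q$ has valuation at most $\gamma mM$. By considering a monomial of top degree, we get $\nu\le\gamma mM+d_0K\Delta$ for $j<K$. Expansions to precision $O(M)$ therefore suffice to compute $Q_u$.

Suppose that $Q_u$ has degree $d\ge1$ and that some monomial of degree $d$ has a unit coefficient. Let $Z^{\boldsymbol\alpha}$ be the lexicographically first such monomial, and let $i$ be the least index with $\alpha_i>0$. Let $\partial$ be the mixed partial derivative with multi-index $\boldsymbol\alpha-\mathbf e_i$, where $\mathbf e_i$ is the $i$th unit vector. Then $\partial Q_u$ is affine in $Z$. Its coefficient of $Z_i$ is $\prod_l\alpha_l!$ times a unit, and this is a unit because $d\le d_0<p$.

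The *candidates* of $u$ are the blocks $z\in H_j$ with
$$(\partial Q_u)(Jz)=0.$$
If $Q_u$ does not have the form assumed above, then $u$ has no candidates. The candidates can be found by enumerating $\mathcal R$.

**Lemma 7.** *Let $f\in\mathcal F$ satisfy $Q(Jf)=0$. There are a set of at most $d_0^2$ exceptional levels and a set $\mathcal T_f\subseteq\mathcal T$ of at most $d_0$ operators with the following property. At every other level $j<K$, the candidates of $u=\sum_{i<j}t^{i\Delta}f_i$ form the set $f_j+(H_j\cap\ker T)$ for some $T\in\mathcal T_f$.*

*Proof.* Write
$$Q(Jf+Z)=\sum_{d=1}^{d_0}G_d(Z),$$
where $G_d$ is homogeneous of degree $d$ over $\mathbb F_q[[t]]$. There is no constant term because $Q(Jf)=0$, and not all $G_d$ vanish because $Q\ne0$. We consider only indices with $G_d\neq0$.

Call $j$ *exceptional* if two of the numbers $v(G_d)+dj\Delta$ differ by less than $\Delta$. For each pair $d\ne d'$, this happens for at most two integers $j$. So there are at most $d_0^2$ exceptional levels.

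Let $j$ be any other level, and let $d$ minimize $v(G_d)+dj\Delta$. Write $f=u+t^{j\Delta}\tilde f$. By (6),
$$Q(Ju+t^{j\Delta}Z)=\sum_{d'}t^{d'j\Delta}\,G_{d'}(Z-J\tilde f).$$
Translation by $J\tilde f$ is an automorphism of $\mathbb F_q[[t]][Z]$ that fixes $t$, so it preserves valuations. The term $d'=d$ thus has valuation $v(G_d)+dj\Delta$, and every other term has valuation larger by at least $\Delta$. Also, $J\tilde f\equiv Jf_j\pmod{t^\Delta}$ by (6). It follows that
$$Q_u(Z)=\overline G_d(Z-Jf_j),\qquad\text{where }\overline G_d:=t^{-v(G_d)}G_d\bmod t^\Delta.$$

The top-degree part of $Q_u$ is $\overline G_d$, which has a unit coefficient. So $\partial$ is defined and depends only on $\overline G_d$. Put $T_d(z)=(\partial\overline G_d)(Jz)$. Then $T_d\in\mathcal T$, and $T_d$ does not depend on $j$. Finally, $(\partial Q_u)(Jz)=T_d(z-f_j)$ and $f_j\in H_j$. The claim follows with $\mathcal T_f$ the set of these operators $T_d$. ∎

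### C. The search

The decoder does not know the exceptional levels. It allows for them by assigning a mass to each prefix. Put
$$w_0=\tfrac14\,(3|\mathcal T|)^{-d_0}\,(Mq^\Delta)^{-d_0^2},$$
so that $1/w_0=M^{O(1)}$. Give mass $1$ to the prefix of level $0$. For $j=0,\dots,K-1$, process each retained prefix $u$ of level $j$ and mass $w$ as follows.

1. Give mass $w/(Mq^\Delta)$ to each of the $q^\Delta$ extensions $u+t^{j\Delta}z$.
2. Divide a further mass $(1-1/M)w$ equally among the extensions by candidates, if there are any.
3. Discard every extension of mass less than $w_0$.

The total mass at each level is at most $1$, so at most $1/w_0$ prefixes are retained per level. The masses are rationals of polynomial bit length. The search therefore takes polynomial time.

Let $f\in\mathcal F$ satisfy $Q(Jf)=0$, and follow its prefixes. An exceptional level multiplies the mass by at least $1/(Mq^\Delta)$. By Lemma 7, any other level $j$ multiplies it by at least $(1-1/M)/|H_j\cap\ker T|$ for some $T\in\mathcal T_f$. By Lemma 6, the denominators belonging to any one $T$ have product at most $3|\mathcal T|$. Since $(1-1/M)^K\ge\frac14$, the mass never falls below $w_0$, and the prefixes of $f$ are all retained.

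For each retained prefix of level $K$, we use linear algebra to find the element of $\mathcal F$ with that prefix, if there is one. We output its evaluation vector if it satisfies (2). By Lemma 4, every required codeword is output. This completes the proof of Theorem 3. ∎

## IX. Theorem 1: Power-constrained codes

### A. Coding scheme

Fix $\rho>0$, which will be the inner rate in nats, and a small $\eta\in(0,1)$. Define
$$\psi(\nu)=\max\Big\{0,\ \rho-\tfrac12\ln\tfrac P\nu\Big\},\qquad\psi(0)=0.$$

**Lemma 8.** *For all large $b$ and all $q\le e^{\rho b}$, there is an injective map $\varphi:\mathbb F_q\to\mathbb Q^b\cap\mathcal B^b(\mathbf 0,\sqrt{bP})$ such that, for all $\mathbf z\in\mathbb R^b$ and $0\le\nu\le Pe^{-\rho}$,*
$$\big|\{a:\|\mathbf z-\varphi(a)\|^2\le b\nu\}\big|\le e^{b(\psi(\nu)+\eta)}.$$

The proof is in Appendix A.

**Codebook.** Take a large prime $p$ and $b=\lceil2\ln p/\rho\rceil$, so that $q\le e^{\rho b}$. Let $\mathcal A$ be given by Theorem 3, with slack $\eta$ and with $\theta$ as in (8) below. Alice's codewords are the vectors $(\varphi(a_1),\dots,\varphi(a_M))$ for $\mathbf a\in\mathcal A$. They all meet the power constraint.

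**Decoder.** Let
$$\kappa=\sup_{\nu>0}\frac{\min\{\rho/2,\psi(\nu)\}}\nu=\begin{cases}\rho e^\rho/(2P),&\rho\le1,\\e^{2\rho-1}/(2P),&\rho\ge1.\end{cases}\tag{7}$$
To evaluate the supremum, note that $\psi$ reaches $\rho/2$ at $\nu=Pe^{-\rho}$. The ratio $\psi(\nu)/\nu$ is nondecreasing up to $\nu=Pe^{1-2\rho}$ and decreasing afterwards. The supremum is attained at the smaller of these two points.

Bob runs the algorithm of Theorem 3 with
$$c_i(a)=\min\Big\{1,\frac{\kappa\|\mathbf y_i-\varphi(a)\|^2+3\eta b}{\ln p}\Big\},\qquad\theta=\frac{(\kappa N+3\eta)b}{\ln p}.\tag{8}$$
He keeps the codewords that lie within distance $\sqrt{nN}$ of $\mathbf y$.

### B. Analysis

*1) Admissibility.* Fix $i$ and put $\nu_a=\|\mathbf y_i-\varphi(a)\|^2/b$. If $c_i(a)<1$, then $\kappa\nu_a<(\ln p)/b\le\rho/2$. By (7), this forces $\psi(\nu_a)\le\kappa\nu_a<\rho/2$, and hence $\nu_a<Pe^{-\rho}$.

Group these symbols by the value of $j=\lfloor\kappa\nu_a/\eta\rfloor$. There are at most $1+\rho/(2\eta)$ groups. Applying Lemma 8 with the largest $\nu_a$ in group $j$ shows that the group has at most $e^{(j+2)\eta b}$ members. Each member contributes at most $e^{-(j+3)\eta b}$ to (1). The sum in (1) is therefore at most $(1+\rho/(2\eta))e^{-\eta b}$, which is at most $1$ for large $p$.

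*2) Correctness.* A codeword within distance $\sqrt{nN}$ of $\mathbf y$ has total cost at most $(\kappa nN+3\eta n)/\ln p=\theta M$. It is therefore listed.

*3) Rate.* As $p\to\infty$, we have $(2\ln p)/b\to\rho$ and $\theta\to(2\kappa N+6\eta)/\rho$. The rate in nats is at least
$$(1-\theta-\eta)\frac{2\ln p}b\ \longrightarrow\ \rho-2\kappa N-(6+\rho)\eta.$$
If $P/N\ge2e$, choose $\rho=\frac12+\frac12\ln\frac P{2N}\ge1$. Then $2\kappa N=\frac12$, and so $\rho-2\kappa N=\frac12\ln\frac P{2N}$. Otherwise, choose the maximizing $\rho\le1$ in the definition of $R_{\rm eff}$.

In both cases $\rho-2\kappa N=R_{\rm eff}\ln2>0$, so $\theta<1$ for small $\eta$ and large $p$. Choosing first $\eta$ small and then $p$ large proves Theorem 1. ∎

## X. Theorem 2: Lattices

### A. Construction

We use the outer code to determine a lattice point modulo $\mathbb Z^n$. A sublattice of $\mathbb Z^n$ of small index then determines the integer part. The following two lemmas are proved in Appendices B and C.

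**Lemma 9.** *Let $\eta>0$, and let $\kappa>\pi$ satisfy $\sum_{z\in\mathbb Z}e^{-\kappa z^2}\le e^{\eta/2}$. For all large primes $p$, with $b=\lceil4\ln p/\ln(\kappa/\pi)\rceil$, there is an injective additive map $\varphi:\mathbb F_q\to p^{-1}\mathbb Z^b/\mathbb Z^b$ such that*
$$\sum_{a\in\mathbb F_q}\exp\big(-\kappa\,\mathrm{dist}(\mathbf z,\varphi(a))^2\big)\le e^{\eta b}\qquad\text{for all }\mathbf z\in\mathbb R^b.$$
*Here $\varphi(a)$ is viewed as a coset of $\mathbb Z^b$.*

**Lemma 10.** *For every $\eta>0$ there is a $\delta>0$ such that the following holds for all large $n$. There is an explicit lattice $\Lambda_0$ with $2^h\mathbb Z^n\subseteq\Lambda_0\subseteq\mathbb Z^n$, where $h=O(\log n)$, and with $\det\Lambda_0\le e^{\eta n}$. Every $\mathbf x\in\Lambda_0$ can be recovered in polynomial time from any $\mathbf y$ with $\|\mathbf y-\mathbf x\|\le\delta\sqrt n$.*

Fix $\eta\in(0,\frac14)$, and take $\delta$ from Lemma 10. Choose a rational $\kappa\ge\max\{\pi e^2,1/(4\delta^2)\}$ to which Lemma 9 applies. For a large prime $p$, take $b$ and $\varphi$ from that lemma, and set
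$$\theta=\frac{(\frac14+\eta)b}{\ln p},\qquad r=\sqrt{\frac n{4\kappa}}\le\delta\sqrt n.$$
As $p\to\infty$, $\theta$ tends to $(1+4\eta)/\ln(\kappa/\pi)<1$. Let $\mathcal A$ be given by Theorem 3 with slack $\eta/\ln(\kappa/\pi)$. Define
$$\Lambda_1=\bigcup_{\mathbf a\in\mathcal A}\varphi(a_1)\times\dots\times\varphi(a_M),\qquad\Lambda=2^h\Lambda_1+\Lambda_0.$$
Since $\varphi$ is additive and injective, $\Lambda_1$ is a lattice containing $\mathbb Z^n$, and $\Lambda_1/\mathbb Z^n\cong\mathcal A$. Multiplication by $2^h$ is an automorphism of this $p$-group. Consequently,
$$\Lambda+\mathbb Z^n=\Lambda_1,\qquad\Lambda\cap\mathbb Z^n=\Lambda_0,\qquad\det\Lambda=\frac{\det\Lambda_0}{|\mathcal A|}.\tag{9}$$
For the middle identity, note that if $\mathbf v\in\Lambda_1$ and $2^h\mathbf v\in\mathbb Z^n$, then $\mathbf v\in\mathbb Z^n$, and so $2^h\mathbf v\in\Lambda_0$. A basis of $\Lambda$ is obtained from generators of $\mathcal A$ and $\Lambda_0$ by computing a Hermite normal form.

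### B. Decoding

Given $\mathbf y$, run the algorithm of Theorem 3 with
$$c_i(a)=\min\Big\{1,\frac{\kappa\,\mathrm{dist}(\mathbf y_i,\varphi(a))^2+\eta b}{\ln p}\Big\}.$$
These costs are admissible by Lemma 9. Suppose that $\mathbf x\in\Lambda$ and $\|\mathbf y-\mathbf x\|\le r$. The class $\mathbf a\in\mathcal A$ of $\mathbf x$ has total cost at most $(\kappa r^2+\eta n)/\ln p=\theta M$, so it is listed.

For each listed $\mathbf a$, pick $\mathbf v\in\Lambda_1$ in that class. Put $\mathbf v_{\mathbf a}=2^hu\mathbf v$, where the integer $u$ satisfies $2^hu\equiv1\pmod p$. Then $\mathbf v_{\mathbf a}$ lies in $\Lambda$ and in the class $\mathbf a$. For the class of $\mathbf x$, (9) gives $\mathbf x-\mathbf v_{\mathbf a}\in\Lambda_0$. Lemma 10 recovers this point from $\mathbf y-\mathbf v_{\mathbf a}$, and hence recovers $\mathbf x$. We discard any result that is not a lattice point within distance $r$ of $\mathbf y$.

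### C. The radius

For large $p$, the dimension bound of Theorem 3 gives
$$\frac1n\ln|\mathcal A|\ge\Big(1-\frac{\eta}{\ln(\kappa/\pi)}\Big)\frac{2\ln p}b-\frac12-2\eta\ge\frac12\ln\frac\kappa\pi-\frac12-3\eta.$$
By (9), $(\det\Lambda)^{2/n}\le e^{8\eta}\pi e/\kappa$. Stirling's formula for the volume of a ball now yields
$$r_{\rm eff}(\Lambda)^2=(1+o(1))\frac n{2\pi e}(\det\Lambda)^{2/n}\le(1+o(1))\,e^{8\eta}\frac n{2\kappa}=(2+o(1))\,e^{8\eta}r^2.$$
Taking $\eta$ small proves Theorem 2. ∎

## XI. Concluding remarks/future directions

We have given polynomial-time list decoders for worst-case Euclidean noise that operate within half a bit of capacity, both with and without a power constraint. Several questions remain.

1. The half bit is lost because (1) has base $p=\sqrt q$. If Theorem 3 held with base $q$, the calculations of Secs. IX and X would give $C_{\rm LD}$ and $r_{\rm eff}$. Our derivative order is limited by the characteristic and by $M/g$, and the Drinfeld–Vlăduţ bound [23] keeps $M/g$ asymptotically below $\sqrt q$. A different tower alone would therefore not remove the loss from this argument.
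2. The exponents in our running times and list sizes are large constants. Can the same rates be achieved with near-linear decoding time, or with the list size $O(\frac1\varepsilon\log\frac1\varepsilon)$ that random codes attain at gap $\varepsilon$ from capacity [4]?
3. Our lattices lie in $p^{-1}\mathbb Z^n$, so their duals contain vectors of constant length. It would be interesting to obtain a comparable radius for a lattice whose dual is also a good packing.

## Appendix A. Proof of Lemma 8

We follow the argument used for random spherical codes in [4, Lemma 2 and App. D]: a bound on the area of a cap, a binomial tail estimate, and a union bound over a net.

Choose $\zeta>0$ so small that, for all $0\le\nu\le Pe^{-\rho}$,
$$\sqrt\nu+3\zeta<\sqrt P\qquad\text{and}\qquad\psi\big((\sqrt\nu+3\zeta)^2\big)\le\psi(\nu)+\eta/2.$$
This is possible because $\psi$ is uniformly continuous on $[0,P]$. Let $\mathcal N$ be a $\zeta\sqrt b$-net of $\mathcal B^b(\mathbf 0,2\sqrt{bP})$ of size $e^{O(b)}$. Draw $q$ independent uniform points from the sphere of radius $\sqrt{bP}$.

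Fix $\mathbf z'\in\mathcal N$ and a positive multiple $s\le\sqrt P$ of $\zeta$. The part of the sphere inside $\mathcal B^b(\mathbf z',s\sqrt b)$ lies on the boundary of a convex subset of that ball. Its area is therefore at most the surface area of the ball. The expected number of sampled points in the ball is thus at most
$$q\,(s/\sqrt P)^{b-1}\le E:=\frac{\sqrt P}\zeta\,e^{b\psi(s^2)}.$$
Put $U=\lceil e^{b(\psi(s^2)+\eta/2)}\rceil$. For large $b$, the ball contains $U$ or more points with probability at most $(eE/U)^U\le2^{-e^{\eta b/2}}$. There are only $e^{O(b)}$ pairs $(\mathbf z',s)$. Hence some outcome has at most $e^{b(\psi(s^2)+\eta/2)}$ points in each of these balls.

Move the points by at most $\zeta\sqrt b$ to distinct rational points of $\mathcal B^b(\mathbf 0,\sqrt{bP})$, and label them by $\mathbb F_q$. Now fix $\mathbf z$ and $\nu$. If $\|\mathbf z\|>2\sqrt{bP}$, there is nothing to count. Otherwise, let $\mathbf z'$ be a nearest net point, and let $s$ be the least multiple of $\zeta$ that is at least $\sqrt\nu+2\zeta$. Every point within $\sqrt{b\nu}$ of $\mathbf z$ came from a sampled point in $\mathcal B^b(\mathbf z',s\sqrt b)$. Since $s\le\sqrt\nu+3\zeta$, there are at most $e^{b(\psi(\nu)+\eta)}$ of them. ∎

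## Appendix B. Proof of Lemma 9

Choose $\varphi$ uniformly among the $\mathbb F_p$-linear maps. It fails to be injective with probability at most $qp^{-b}$, which is less than $\frac12$ for large $p$. Define
$$\Theta(\mathbf z)=\sum_{a\in\mathbb F_q}\ \sum_{\mathbf v\in\varphi(a)}e^{-\kappa\|\mathbf z-\mathbf v\|^2}.$$
For $a\ne0$, the coset $\varphi(a)$ is uniform. Comparing a sum with an integral gives
$$\mathbb E\,\Theta(\mathbf 0)\le e^{\eta b/2}+q\Big(\frac1p\sum_{z\in\mathbb Z}e^{-\kappa z^2/p^2}\Big)^b\le e^{\eta b/2}+q\Big(\sqrt{\frac\pi\kappa}+\frac1p\Big)^b.$$
The choice of $b$ gives $q(\pi/\kappa)^{b/2}\le1$. As $b=O(\log p)$, the last term is at most $2$ for large $p$, and so $\mathbb E\,\Theta(\mathbf 0)\le\frac12e^{\eta b}$. By Markov's inequality, some injective $\varphi$ has $\Theta(\mathbf 0)\le e^{\eta b}$.

For this $\varphi$, the function $\Theta$ is a Gaussian summed over a lattice. By Poisson summation, its Fourier coefficients are nonnegative, so $\Theta(\mathbf z)\le\Theta(\mathbf 0)$ for every $\mathbf z$. The sum in the lemma is at most $\Theta(\mathbf z)$. ∎

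## Appendix C. Proof of Lemma 10

The lattice is a multilevel parity-check lattice in the style of Barnes and Sloane [27]. Let $h_2$ denote the binary entropy function.

*1) Binary syndromes.* Let $0<\tau\le\frac1{16}$, possibly depending on $n$. We first construct a binary matrix $S$ with $n$ columns and at most
$$2n\big(h_2(2\sqrt\tau)+\sqrt\tau\big)$$
rows, such that any $\mathbf e\in\mathbb F_2^n$ of weight at most $\tau n$ can be recovered from $S\mathbf e$. The running time is polynomial in $n$, uniformly in $\tau$.

Split $\mathbf e$ into segments of $u=\lceil\log(n+1)\rceil$ bits, padding the last with zeros. Put $w=\lfloor\sqrt\tau\,u\rfloor$. In time $2^{O(u)}$, greedily construct a maximal linear code of length $u$ with no nonzero word of weight at most $2w$. Its covering radius is at most $2w$, so its redundancy is at most $u\,h_2(2\sqrt\tau)$. Include in $S\mathbf e$ the syndrome of each segment for this code.

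Minimum-weight decoding of these syndromes is correct on all but at most $w'=\lfloor\sqrt\tau\,n/u\rfloor$ segments. View the segments as elements of $\mathbb F_{2^u}$, and also include $2w'$ Reed–Solomon syndromes of the resulting word. The Berlekamp–Massey algorithm then corrects the remaining segments. The two parts of $S$ have at most $2n\,h_2(2\sqrt\tau)$ and $2\sqrt\tau\,n$ rows, respectively.

*2) The lattice.* Let $\delta\le\frac1{16}$ be a positive rational, and let $h$ be the least positive integer with $2^{h-1}>2\delta\sqrt n$. For $0\le j<h$, let $S_j$ be the matrix above for $\tau_j=16\delta^24^{-j}$, viewed as an integer matrix. Put
$$\Lambda_0=\{\mathbf x\in\mathbb Z^n:S_j\mathbf x\equiv\mathbf 0\pmod{2^{j+1}}\ \text{ for }0\le j<h\}.$$
This lattice contains $2^h\mathbb Z^n$, and
$$\frac1n\log\det\Lambda_0\le2\sum_{j\ge0}(j+1)\big(h_2(8\delta2^{-j})+4\delta2^{-j}\big).$$
By dominated convergence, the right side tends to zero with $\delta$. We choose $\delta$ so that $\det\Lambda_0\le e^{\eta n}$.

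*3) Decoding.* Round $\mathbf y$ to a nearest integer vector $\mathbf z$, and let $\mathbf w=\mathbf z-\mathbf x$. In each coordinate, $\mathbf z$ is at least as close to $\mathbf y$ as $\mathbf x$ is. Hence $\|\mathbf w\|\le2\delta\sqrt n$.

Let $\mathbf w^{(j)}$ be the residue of $\mathbf w$ modulo $2^j$ with entries in $(-2^{j-1},2^{j-1}]$. Then $\mathbf w^{(0)}=\mathbf 0$ and $\mathbf w^{(h)}=\mathbf w$. Suppose that $\mathbf w^{(j)}$ is known, and put
$$\mathbf e^{(j)}=2^{-j}(\mathbf w-\mathbf w^{(j)})\bmod2.$$
This vector is supported on the entries of $\mathbf w$ of magnitude at least $2^{j-1}$. There are at most $4\delta^2n/4^{j-1}=\tau_jn$ such entries. Since $\mathbf x\in\Lambda_0$,
$$S_j(\mathbf w-\mathbf w^{(j)})\equiv S_j(\mathbf z-\mathbf w^{(j)})\pmod{2^{j+1}},$$
and the right side is known. Dividing by $2^j$ gives $S_j\mathbf e^{(j)}$ modulo $2$, from which step 1 recovers $\mathbf e^{(j)}$. This determines $\mathbf w^{(j+1)}$. After $h$ rounds we know $\mathbf w$, and hence $\mathbf x$. ∎
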